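\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section} \allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\begin{document}
\title{Symplectic rigidity of Poisson manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
{\def\thefootnote{*}\footnotetext[1]%
{{\it 2020 Mathematics Subject Classification: 53D17, 53D35, 32Q65}.}}
\begin{center} \begin{minipage}{12cm}
A{\footnotesize BSTRACT. We prove that Gromov's compactness theorem
holds, for suitable almost complex structures, in every open leaf of a
closed Poisson manifold, and more generally in every leaf with
semisimple isotropy. Nothing is assumed about the singularities on the
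boundary of the leaf. We deduce a theorem of Hartogs type: a Poisson
structure on $\mathbb{R}^{2n}$, $n\geq2$, which is standard outside a
compact set is symplectic, with an explicit bound for its Pfaffian. This
is false for Dirac structures and for Poisson structures of class
$C^{1,\delta}$, $\delta<1$. We also extend to Poisson manifolds McDuff's
theorem on rational and ruled surfaces and the non-fillability of
overtwisted contact manifolds.}
\end{minipage}
\end{center}
\vspace{5mm}

\section{Introduction}
Unless the contrary is stated, all the objects below are smooth. A
closed manifold is compact and has no boundary.

The geometry of a Poisson manifold near a point is described by
Weinstein's splitting theorem \cite{W83}. Near an embedded symplectic
leaf it is described by Vorobiev's coupling data \cite{Vor}. Dufour and
Wade \cite{DW} and Vaisman \cite{V} extended this description to Dirac
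structures, and Vaisman also used coupling to study submanifolds. These
semilocal results take the leaf as given, and any symplectic manifold
may play this role. We study the corresponding global question, which
belongs to the program of rigidity and flexibility in Poisson geometry
\cite{CF}: do the leaves of a {\it closed} Poisson manifold obey the
rigidity theorems of closed symplectic manifolds?

Those theorems rest on the compactness of spaces of holomorphic curves
\cite{Gr}, and they fail on general open symplectic manifolds. The
leaves of a regular Poisson structure on a closed manifold have bounded
geometry, so curves of bounded area cannot escape. For log-symplectic
manifolds, Alboresi \cite{Al} controlled the curves by means of the
normal form along the singular hypersurface, and obtained analogues of
theorems of McDuff. In general, however, the singular set may be wild,
the Poisson tensor may vanish there to infinite order, and no normal
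form exists. Cavalcanti and M\u{a}rcu\c{t} \cite{CM} used this freedom
to construct many Poisson structures with compact support. They pointed
out that none of the obstructions of symplectic topology was known to
persist in the Poisson category.

Let us recall the notions involved. For a Poisson bivector field $P$ on
$M$ we write $\{f,g\}=P(df,dg)$ and $X_f=\sharp_Pdf=\{f,\cdot\}$. The
symplectic form $\omega$ of a leaf $S$ satisfies $i(X_f)\omega=-df|_S$.
The {\it isotropy algebra} at $x\in S$ is
\begin{equation}\label{isotropy}
\mathfrak{g}_x=\ker\sharp_{P_x}=ann\,T_xS,\qquad [d_xf,d_xg]=d_x\{f,g\}.
\end{equation}
It gives the linear part of the transversal Poisson structure of $S$,
and its isomorphism class is constant along $S$. We count the zero
algebra as semisimple, so that open leaves have semisimple isotropy.
Finally, a positive density $\mu$ on $M$ defines the {\it modular vector
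field} $Z$ \cite{W97} by
\begin{equation}\label{modular}
Zf=div_\mu X_f.
\end{equation}
For the Lebesgue density of a Euclidean space, $Z^i=\sum_j\partial_jP^{ij}$.

Our basic result is that every leaf with semisimple isotropy of a closed
Poisson manifold carries almost complex structures for which Gromov
compactness holds (Corollary \ref{compactness}). Its main consequences
are the following.

First, let $n\geq2$, and let $P$ be a Poisson structure on
$\mathbb{R}^{2n}$ which is the standard symplectic one outside the ball
of radius $R$. Then $P$ is non degenerate everywhere, and its Pfaffian
satisfies
\begin{equation}\label{harnack}
|\log{\rm Pf}(P)|\leq\frac{1}{2}R^2\,{\rm Lip}(Z),
\end{equation}
where ${\rm Lip}$ is the Euclidean Lipschitz constant (Theorem
\ref{hartogs}). Thus singular points cannot be created inside a Darboux
ball. Second, a closed, connected Poisson $4$-manifold is a rational
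symplectic surface as soon as one of its open leaves contains a
symplectic sphere of positive self-intersection. If the
self-intersection is zero, then, after blowing down, the structure of
the leaf is coupling with a fibration by spheres (Theorem \ref{ruled}).
Third, a leaf with semisimple isotropy contains no overtwisted
hypersurface of contact type, and overtwisted contact manifolds have no
Poisson fillings (Theorem \ref{tight} and Corollary \ref{fillings}).
Some hypothesis on the isotropy is necessary for our method (Remark
\ref{isotropyneeded}), and we prove nothing about the remaining leaves.

The proof of the basic result has two steps. In Section 2 we show that,
on the leaf, $Z$ is the Hamiltonian vector field of a {\it proper}
function $H$. Since $Z$ is smooth on the closed manifold $M$, it has no
short periodic orbits. In Section 3 we stretch an almost complex
structure along the levels of $H$, and show that a holomorphic curve
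must then spend a definite amount of area per unit of $H$. Hamiltonians
without short orbits come from the work of Hofer and Zehnder \cite{HZ}.
On closed manifolds, Hofer and Viterbo \cite{HV} bounded their
oscillation by areas of holomorphic spheres. We use this relation in the
opposite direction, to confine the curves. Stretching along energy
levels which need not be of contact type was used by Fish and Hofer
\cite{FH}; our estimate is elementary and does not depend on their work.
Once the curves are confined, the arguments of Sections 4 and 5 follow
McDuff \cite{M90,M91}.

We use the standard theory of holomorphic spheres as presented in
\cite{MS}. For leaves of dimension at least $8$, and only for them, one
step also uses the virtual count of spheres. All almost complex
structures $J$ are compatible with $\omega$, and
$g_J=\omega(\cdot,J\cdot)$. A {\it curve} is a $J$-holomorphic map $u$
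defined on a closed, connected, possibly nodal Riemann surface, and
${\rm area}(u)=\int u^*\omega$.

\section{The modular function of a leaf}
\begin{defin}\label{slowdef} {\rm A function $H$ on a symplectic
manifold is {\it $\tau$-slow} $(\tau>0)$ if $X_H$ has no non constant
periodic orbit of period $\leq\tau$. An {\it exhaustion} is a proper
function which is bounded below. A {\it slow exhaustion} is an
exhaustion which is $\tau$-slow for some $\tau$.}\end{defin}

A theorem of Yorke \cite{Y} states that the non constant periodic orbits
of a Lipschitz vector field $V$ of a Euclidean space have periods
\begin{equation}\label{yorke}
T\geq2\pi/{\rm Lip}(V).
\end{equation}
By embedding a manifold in a Euclidean space we see that, for any smooth
vector field, the periods of the non constant orbits contained in a
given compact set have a positive lower bound.

\begin{rem}\label{modify} {\rm If $H$ is a slow exhaustion, so is
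$\chi\circ H$ whenever $0\leq\chi'\leq1$ and $\chi(t)\to\infty$ as
$t\to\infty$. Hence a slow exhaustion can be chosen to vanish on a
prescribed compact set. In particular, its existence is not affected by
a modification of the symplectic manifold inside a compact
set.}\end{rem}

\begin{theorem}\label{modularthm} Let $S$ be a leaf with semisimple
isotropy of a closed Poisson manifold $(M,P)$. Then $S$ is embedded and
has a slow exhaustion $H$ whose Hamiltonian vector field is the
restriction of a modular vector field of $M$.\end{theorem}
\begin{proof} Let $dim\,S=2k$. Fix a Riemannian metric on $M$, with
density $\mu$ and connection $\nabla$. Let $M_k$ be the compact set
where $rank\,P\leq2k$. At a point of rank $2k$, let $\det\kappa_x$ be
the determinant of the Killing form of $\mathfrak{g}_x$ in an
orthonormal basis; it is $1$ if $\mathfrak{g}_x=0$. Define
$\rho:M_k\to[0,\infty)$ by
\begin{equation}\label{rho}
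\rho(x)=|P^k_x|\,|\det\kappa_x|^{1/2}
\end{equation}
at the points of rank $2k$, and by $\rho=0$ at the other points. For
$a,b\in\mathfrak{g}_x$, formula (\ref{isotropy}) gives
$[a,b]=(\nabla P)(a,b)$. Therefore $\det\kappa$ is bounded, and $\rho$
is continuous on $M_k$.

The set $M^+_k=\{\rho>0\}$ is the union of the $2k$-dimensional leaves
with semisimple isotropy. Near $x\in M_k^+$, the splitting theorem
identifies $M$ with the product of a plaque of the leaf and a
transversal Poisson structure $\Pi$, with $\Pi(0)=0$. The set $M_k$
corresponds to the zeros of $\Pi$. The differential of $\Pi$ at $0$ is
the transpose of the bracket of $\mathfrak{g}_x$, and it is injective
because $[\mathfrak{g}_x,\mathfrak{g}_x]=\mathfrak{g}_x$. Thus $0$ is an
isolated zero, and $M_k^+$ coincides with the plaque near $x$. It
follows that the leaves contained in $M_k^+$ are embedded and open in
$M_k^+$, hence also closed in $M_k^+$. Consequently, the sets
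$S\cap\{\rho\geq\varepsilon\}$ are compact, and
\begin{equation}\label{H}
H=-\log\rho|_S
\end{equation}
is a smooth exhaustion of $S$.

The Liouville density $|\omega^k|$ of $TS$ and the density defined by
the Killing form on the normal bundle $\mathfrak{g}^*$ yield a density
$\nu$ of $TM|_S$. Up to constant factors, these two densities are
obtained from the Riemannian ones by multiplication with $|P^k|^{-1}$
and $|\det\kappa|^{-1/2}$, respectively. Hence $\nu$ is a constant
multiple of $e^H\mu$. The flow of any $X_f$ preserves $S$ and $\omega$,
and it acts on the conormal spaces by Lie algebra isomorphisms. Therefore
it preserves $\nu$, which means that $X_fH+div_\mu X_f=0$ on $S$. By
(\ref{modular}), $Zf=\{H,f\}$ on $S$ for every $f\in C^\infty(M)$, i.e.,
\begin{equation}\label{ZXH}
Z|_S=X_H.
\end{equation}
Since $Z$ is smooth on the closed manifold $M$, the function $H$ is
slow.\end{proof}

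The computation of (\ref{ZXH}) is local. For an open leaf of a Poisson
structure on $\mathbb{R}^{2n}$ it gives the familiar formula $Z=X_H$
with $H=-\log|{\rm Pf}(P)|$.

\section{Holomorphic curves in a leaf}
In this section $(S,\omega)$ is any symplectic manifold with a
$\tau$-slow exhaustion $H$, and $X=X_H$. We fix an almost complex
structure $J_0$, and norms without an index refer to $g_{J_0}$. We first
show that a short loop cannot almost follow the flow of $X$.

\begin{lemma}\label{loops} Let $Q\subseteq S$ be a compact set without
critical points of $H$, let $Q'$ be a compact neighborhood of $Q$, and
let $B>0$. There exists $c>0$ with the following property. If $\lambda$
is a $1$-form with $\|\lambda\|_{C^1(Q')}\leq B$, and
$\gamma:\mathbb{R}/T\mathbb{Z}\to Q$ is a loop with $0<T\leq\tau$ and
$\lambda(\dot\gamma)=1$, then
$$\int_0^T|\dot\gamma-X|^2dt\geq c.$$\end{lemma}
\begin{proof} Otherwise there are $\lambda_i,\gamma_i,T_i$ for which the
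integrals $\varepsilon_i$ tend to $0$. By the Schwarz inequality,
\begin{equation}\label{schwarz}
\int_0^{T_i}|\dot\gamma_i-X|\,dt\leq\sqrt{T_i\varepsilon_i}.
\end{equation}
We may assume that $T_i\to T\in[0,\tau]$ and that $\gamma_i(0)$
converges.

If $T>0$, then (\ref{schwarz}) and Gronwall's inequality show that the
$\gamma_i$ converge to an orbit of $X$ in $Q$ which closes at time $T$.
It is not constant because $X\neq0$ on $Q$. This contradicts the
slowness of $H$.

If $T=0$, the length of $\gamma_i$ is at most
$T_i\max_Q|X|+\sqrt{T_i\varepsilon_i}$, which tends to $0$. Then
$\gamma_i$ bounds a disc in $Q'$ whose area is at most a constant times
the square of this length. Stokes' formula gives
$$T_i=\int_{\gamma_i}\lambda_i\leq C(T_i^2+T_i\varepsilon_i),$$
with $C$ independent of $i$. After division by $T_i$ we get a
contradiction.\end{proof}

For any almost complex structure $J$, we define on the regular set of
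$H$
\begin{equation}\label{elambda}
e_J=g_J(X,X),\qquad\lambda_J=\frac{1}{e_J}\,g_J(X,\cdot),\qquad
\xi_J=\{X,JX\}^{\perp_{g_J}}.
\end{equation}
Since $dH=-\omega(X,\cdot)$, we have
\begin{equation}\label{dHJ}
\ker dH=\mathbb{R}X\oplus\xi_J,\qquad dH\circ J=-e_J\lambda_J.
\end{equation}

\begin{theorem}\label{confine} For every $\varepsilon>0$ there exist an
almost complex structure $J_*$, equal to $J_0$ near the critical set of
$H$, and a neighborhood $\mathcal{U}$ of $J_*$ in the strong (Whitney)
$C^1$ topology, such that every $J$-holomorphic curve $u$ with
$J\in\mathcal{U}$ satisfies
\begin{equation}\label{osc}
\max(H\circ u)-\min(H\circ u)\leq\frac{{\rm area}(u)}{\tau}+\varepsilon.
\end{equation}\end{theorem}
\begin{proof} The set of critical values of $H$ is closed, because $H$
is proper, and has measure zero. Choose a locally finite family of
disjoint compact intervals $I_j$ of regular values such that the
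complement of $I=\bigcup I_j$ in $\mathbb{R}$ has measure less than
$\varepsilon$. Enlarge them slightly to compact intervals $I_j'$ which
are still disjoint, locally finite and made of regular values. Apply
Lemma \ref{loops} to
$$Q_j=H^{-1}(I_j),\qquad Q_j'=H^{-1}(I_j'),\qquad
B_j=1+\|\lambda_{J_0}\|_{C^1(Q_j')},$$
and let $c_j$ be the resulting constant.

Take a function $N\geq1$ on $S$ which equals $1$ outside
$\bigcup Q_j'$ and satisfies $N>\tau e_{J_0}/c_j$ on $Q_j$. Put
$J_*=J_0$ outside $\bigcup Q_j'$, and define on the regular set of $H$
\begin{equation}\label{stretch}
J_*|_{\xi_{J_0}}=J_0,\qquad J_*X=\frac{1}{N}J_0X,\qquad J_*(J_0X)=-NX.
\end{equation}
This structure is compatible with $\omega$. It has the same form
$\lambda$, the same distribution $\xi$ and the same metric on $\xi$ as
$J_0$, while $e_{J_*}=e_{J_0}/N$. Therefore $J=J_*$ satisfies, for all
$j$, the inequalities
\begin{equation}\label{open}
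\|\lambda_J\|_{C^1(Q_j')}<B_j,\qquad
\frac{g_J(\zeta,\zeta)}{e_J}>\frac{\tau}{c_j}|\zeta|^2\quad
(0\neq\zeta\in\xi_J|_{Q_j}).
\end{equation}
These conditions define an open set $\mathcal{U}$ of the strong $C^1$
topology.

Let $J\in\mathcal{U}$. Consider first a curve $u$ defined on a smooth
Riemann surface $(\Sigma,{\rm j})$, and put $h=H\circ u$. Let
$a\in I_j\cap h(\Sigma)$ be a regular value of $h$, and take a circle in
$h^{-1}(a)$. If $v\neq0$ is tangent to this circle, (\ref{dHJ}) gives
$$0\neq dh({\rm j}v)=-e_J\lambda_J(u_*v).$$
Hence the circle has a parameter $t\in\mathbb{R}/T\mathbb{Z}$ for which
its image $\gamma$ satisfies $\lambda_J(\dot\gamma)=1$. Then
$\dot\gamma=X+\zeta$ with $\zeta\in\xi_J$, and for $v=\partial/\partial t$
we have
$$(u^*\omega)(v,{\rm j}v)=e_J+g_J(\zeta,\zeta),\qquad
|dh({\rm j}v)|=e_J.$$
Thus, in the coarea formula for the integral of the non negative form
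$u^*\omega$, the circle contributes
\begin{equation}\label{cost}
T+\int_0^T\frac{g_J(\zeta,\zeta)}{e_J}\,dt
\end{equation}
to the integrand at the level $a$. If $T>\tau$, this is at least $\tau$.
If $T\leq\tau$, the second term is at least $\tau$, by (\ref{open}) and
Lemma \ref{loops}. Since almost all values of $h$ are regular, we obtain
\begin{equation}\label{measure}
{\rm area}(u)\geq\tau\cdot{\rm measure}\,(I\cap h(\Sigma)).
\end{equation}
By summing over the components, (\ref{measure}) also holds for nodal
curves. Since $h(\Sigma)$ is an interval, (\ref{osc}) follows.
\end{proof}

\begin{corol}\label{compactness} Let $S$ be a symplectic manifold with a
slow exhaustion, for instance a leaf with semisimple isotropy of a
closed Poisson manifold. Any almost complex structure on $S$ can be
changed, outside a prescribed compact set, into a structure $J_*$ with
the following property. For all $J$ in a strong $C^1$ neighborhood of
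$J_*$, the stable $J$-holomorphic maps of a given genus, with a given
number of marked points and with area at most $A$, which meet a given
compact set, form a compact space.\end{corol}
\begin{proof} By Remark \ref{modify} we may assume that $H$ vanishes
near the prescribed set. Apply Theorem \ref{confine}. By (\ref{osc}),
the curves under consideration lie in one compact sublevel set of $H$,
where Gromov's theorem applies.\end{proof}

\section{Poisson structures which are standard at infinity}
Let $(S,\omega)$ have dimension $2n\geq4$. A {\it hyperplane of size
$A$} in $S$ is a submanifold $D$ with a neighborhood $V$ such that
$(V,D)$ is symplectomorphic to a neighborhood of $\mathbb{C}P^{n-1}$ in
$\mathbb{C}P^n$, for the Fubini-Study form which gives the lines area
$A$.

\begin{prop}\label{hyperplane} Let $S$ be connected and contain a
hyperplane $D$ of size $A$. If $H$ is a $\tau$-slow exhaustion of $S$
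which vanishes near $D$, then $|H|\leq A/\tau$. In particular, a
connected symplectic manifold which has a hyperplane and a slow
exhaustion is compact.\end{prop}
\begin{proof} Let $J_0$ be the standard complex structure near $D$. Fix
$\varepsilon>0$ and take $J_*$ and $\mathcal{U}$ from Theorem
\ref{confine}; then $J_*$ is standard near $D$. Let $\ell\in H_2(S)$ be
the class of a line of $D$. We consider stable maps of genus zero and
class $\ell$, with two marked points.

Fix distinct points $p,q\in D$, and let $u$ be such a $J_*$-holomorphic
map which sends the marked points to $p$ and $q$. A non constant
component of $u$ which lies in $D$ has intersection number with $D$
equal to its degree. Any other non constant component meets $D$ in
finitely many points, with positive multiplicities. Since
$\ell\cdot D=1$, exactly one non constant component meets $D$, and either
it is a line of $D$ or it meets $D$ at a single point. The image of $u$
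contains $p$ and $q$, so this component is the line $pq$. It has the
whole area $A$, so there are no other non constant components. Thus $u$
is unique. Its normal bundle is $\mathcal{O}(1)^{n-1}$. Hence $u$ is
regular, and the evaluation at the two marked points is a local
diffeomorphism at $u$ from the moduli space to $S\times S$.

Assume first that $2n\leq6$, so that $S$ is semipositive. Let $O$ be a
small ball around $p$ on which $H=0$. For $J\in\mathcal{U}$, all the
stable maps of class $\ell$ which meet $O$ lie in the compact set
$$K=\{|H|\leq A/\tau+\varepsilon\}.$$
Choose a generic $J\in\mathcal{U}$ by a $C^\infty$ small perturbation of
$J_*$ on a compact neighborhood of $K$. By \cite[Section 6.6]{MS}, the
evaluation map of the simple spheres is proper over $O\times S$ outside
a closed subset of codimension at least two. Hence it has a degree
modulo $2$ over the connected manifold $O\times S$. If the perturbation
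is small enough, compactness and the implicit function theorem show that
exactly one stable map passes through $(p,q)$, and that it is a regular
point of the evaluation map. So the degree is $1$. Therefore a dense set
of points of $S$ lies on curves of class $\ell$ which meet $O$, and
$S=K$.

For $2n\geq8$ we replace the degree by the virtual count of stable maps
\cite{FO,Pa}. We use two of its properties. It equals the signed count
when the constrained moduli space is regular, in particular it is zero
when this space is empty. Also, it does not change when a point
constraint is moved along a path over which the moduli space is compact.
The cited constructions take place in a neighborhood of the images of
the curves, and the compactness of the target serves there only to make
the moduli space compact. In our case this is provided by Corollary
\ref{compactness}. The count through $(p,q)$ is not zero. By moving $q$
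along a path, we find a stable $J_*$-holomorphic map of class $\ell$
through $p$ and any given point of $S$. Again $S=K$.

Now let $\varepsilon\to0$. The last assertion follows from Remark
\ref{modify}, since a manifold with a bounded exhaustion is compact.
\end{proof}

Let $P_0=\sum\partial_{x_i}\wedge\partial_{y_i}$ on $\mathbb{R}^{2n}$,
and define the Pfaffian of a bivector field by $P^n={\rm Pf}(P)P_0^n$.

\begin{theorem}\label{hartogs} Let $n\geq2$, and let $P$ be a Poisson
structure on $\mathbb{R}^{2n}$ which equals $P_0$ outside the ball of
radius $R$. Then $P$ is symplectic and satisfies {\rm(\ref{harnack})}.
If $n=2$, it is isomorphic to $P_0$.\end{theorem}
\begin{proof} Let $U$ be the connected component of
$\{{\rm Pf}(P)\neq0\}$ which contains the exterior of the ball, and put
$H=-\log{\rm Pf}(P)$ on $U$. Then $H=0$ outside the ball. By
(\ref{ZXH}) and (\ref{yorke}), $H$ is $\tau$-slow for every
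$\tau<2\pi/{\rm Lip}(Z)$.

Take $R'>R$. Intersect $U$ with the closed ball of radius $R'$, and
collapse the Hopf circles of the boundary sphere. The result is a
connected symplectic manifold $S$ with a hyperplane of size
$\pi R'^2$. The function $H$ descends to $S$ and vanishes near the
hyperplane. It is an exhaustion, because ${\rm Pf}(P)$ is bounded and
vanishes on the boundary of $U$. Proposition \ref{hyperplane} gives
$|H|\leq\pi R'^2/\tau$. In the limit we obtain (\ref{harnack}) on $U$.
Hence $U$ has no boundary points, and $U=\mathbb{R}^{2n}$.

The last assertion is now Gromov's theorem that a symplectic structure
on $\mathbb{R}^4$ which is standard at infinity is symplectomorphic to
the standard one \cite{Gr}, \cite[Section 9.4]{MS}.\end{proof}

\begin{theorem}\label{compactleaf} Let $S$ be a leaf with semisimple
isotropy of a closed, connected Poisson manifold $(M,P)$. If $S$
contains a hyperplane, then $S$ is compact. If, moreover, $S$ is open,
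then $P$ is symplectic on all of $M$.\end{theorem}
\begin{proof} Combine Theorem \ref{modularthm} and Proposition
\ref{hyperplane}.\end{proof}

We now show that the hypotheses are needed. Theorem \ref{hartogs} is
false for $n=1$, where every bivector field is Poisson. For the other
examples, let $\alpha$ be a contact form on a manifold $Y$, with Reeb
vector field $R_\alpha$, and let $\Lambda_\alpha$ be the bivector field
which inverts $d\alpha$ on $\ker\alpha$. The symplectization
$((0,\infty)\times Y,d(s\alpha))$ has the Poisson tensor
\begin{equation}\label{cone}
\partial_s\wedge R_\alpha+s^{-1}\Lambda_\alpha.
\end{equation}
The substitution $s=e^{1/r}$ turns it into
\begin{equation}\label{flat}
e^{-1/r}(\Lambda_\alpha-r^2\partial_r\wedge R_\alpha),
\end{equation}
which vanishes to infinite order at $r=0$. Thus the positive end can be
closed up by zeros of the Poisson structure, as observed in \cite{CM}.

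\begin{prop}\label{sharp} Let $n\geq2$.

i) There is a Dirac structure on $\mathbb{R}^{2n}$ which is the graph of
$P_0$ outside a ball and has the origin as a leaf.

ii) There is a Poisson structure on $\mathbb{R}^{2n}$, of class
$C^{1,\delta}$ for all $\delta<1$, which equals $P_0$ outside a ball,
vanishes at the origin, and is smooth and non degenerate elsewhere.

iii) Theorem {\rm\ref{hartogs}} remains true for Poisson structures of
class $C^{1,1}$ which are smooth where they are non degenerate.
\end{prop}
\begin{proof} Let $r$ be the radius and $\alpha$ the standard contact
form of the unit sphere, so that $P_0$ corresponds to $d(r^2\alpha/2)$.
Consider the forms $d(f(r)\alpha)$, where $f=r^2/2$ for $r\geq1$.

For i), take $f=e^{1/r}$ near $0$. The graph of this closed form is a
Dirac structure on $\mathbb{R}^{2n}\setminus\{0\}$. Near $0$ it is the
graph of the bivector field (\ref{flat}), which extends smoothly by
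zero.

For ii), take $f>0$ with $f'>0$ and $f=-1/\log r$ near $0$. The form is
symplectic. By (\ref{cone}), its Poisson tensor near $0$ is
$$(\log r)^2\,r\partial_r\wedge R_\alpha-(\log r)\Lambda_\alpha.$$
The Cartesian coefficients of $r\partial_r\wedge R_\alpha$ and of
$\Lambda_\alpha$ are smooth away from $0$ and homogeneous of degree $2$.
This gives the stated regularity.

For iii), the proof of Theorem \ref{hartogs} uses only the continuity of
$P$, its smoothness on $U$, and the Lipschitz property of $Z$.
\end{proof}

\begin{rem}\label{isotropyneeded} {\rm Theorem \ref{modularthm} does not
hold for all leaves. A minimal nilpotent coadjoint orbit of
$\mathfrak{sp}(2n,\mathbb{R})$ is symplectomorphic to
$(\mathbb{R}^{2n}\setminus\{0\})/\{\pm1\}$. It is a leaf of a closed
Poisson manifold, since the dual of any Lie algebra is isomorphic to the
interior of the support of a compactly supported Poisson structure
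\cite{CM}. A slow exhaustion of this orbit would lift to
$\mathbb{R}^{2n}\setminus\{0\}$. After making it vanish near the unit
sphere and collapsing the Hopf circles there, we would get a slow
exhaustion of $\mathbb{C}P^n$ minus a point. For $n\geq2$ this
contradicts Proposition \ref{hyperplane}.}\end{rem}

\section{Submanifolds of closed Poisson manifolds}
In this section we study what a single submanifold of a leaf implies
about the whole structure. We begin with symplectic spheres in dimension
$4$. For symplectic manifolds the following theorem is due to McDuff
\cite{M90}; the log-symplectic case was studied in \cite{Al}. An {\it
exceptional sphere} is an embedded symplectic sphere of
self-intersection $-1$.

\begin{theorem}\label{ruled} Let $(M,P)$ be a closed, connected Poisson
$4$-manifold, and let $C$ be an embedded symplectic sphere in an open
leaf $S$.

i) If $C\cdot C>0$, then $P$ is symplectic, and $M$ is a symplectic
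blow-up of $\mathbb{C}P^2$ or of $S^2\times S^2$.

ii) If $C\cdot C=0$, then, after blowing down finitely many exceptional
spheres disjoint from $C$, the leaf $S$ is a bundle over a surface whose
fibers are symplectic spheres, and $C$ is a fiber. In particular, the
structure of the leaf is then coupling with this fibration in the sense
of {\rm\cite{V}}.\end{theorem}
\begin{proof} i) Blow up $C\cdot C-1$ small balls centered on $C$. The
proper transform of $C$ has self-intersection $1$, so it is a hyperplane
by the symplectic neighborhood theorem. By Theorem \ref{compactleaf} the
blown-up leaf is compact. Hence $S=M$, and the classification is
McDuff's \cite{M90}.

ii) Blowing down an exceptional sphere of $S\setminus C$ gives a closed
Poisson manifold and lowers $dim\,H_2(M;\mathbb{Z}/2)$. So we may assume
that $S\setminus C$ contains no exceptional sphere. A closed
neighborhood of $C$ is a symplectic product of $C$ and a disc. Choose
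$J$ as in Corollary \ref{compactness}, equal to a product on this
neighborhood and generic outside it. Then every simple $J$-holomorphic
sphere has $c_1\geq1$. Indeed, either it is a fiber of the product or it
is regular, of index $2c_1-2\geq0$.

We claim that every stable curve of genus zero in the class of $C$ is an
embedded sphere. Since $c_1(C)=2$, there are three cases. If the curve
is one simple sphere, it is embedded by the adjunction formula. If it
covers a simple sphere $E$ twice, then $c_1(E)=1$ and $E\cdot E=0$,
which is impossible because these numbers have the same parity. In the
last case it consists of two distinct simple spheres $E_1,E_2$ with
$c_1(E_i)=1$. The numbers $E_i\cdot C$ are non negative and have sum
zero, so both spheres are disjoint from $C$. Moreover,
$$E_i\cdot E_i=E_i\cdot C-E_1\cdot E_2\leq-1.$$
The adjunction formula gives $E_i\cdot E_i\geq-1$, with equality only
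for embedded spheres. So $E_i$ is an exceptional sphere in
$S\setminus C$, which we have excluded. This proves the claim.

Embedded spheres of self-intersection zero are regular \cite{HLS}, and
the nearby spheres form a smooth foliation of a neighborhood \cite{M90,We}. Let
$\mathcal{M}_1$ be the space of the spheres in the class of $C$ with one
marked point. The evaluation map $\mathcal{M}_1\to S$ is therefore a
local diffeomorphism. It is injective by positivity of intersections,
and it is proper by the claim and Corollary \ref{compactness}. Since $S$
is connected, it is a diffeomorphism. Forgetting the marked point gives
the required bundle. The coupling condition means that the
$\omega$-orthogonal distribution of the fibers is complementary to them,
and this holds because the fibers are symplectic.\end{proof}

Next we consider hypersurfaces. A closed hypersurface $Y$ of a
symplectic manifold is of {\it contact type} if it has a collar
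$(1-\eta,1+\eta)\times Y$ on which $\omega=d(s\alpha)$, for a contact
form $\alpha$. Overtwistedness is understood in the sense of
\cite{E89,BEM}. We use two flexibility theorems. First, every almost
contact structure on a closed manifold is homotopic to an overtwisted
contact structure \cite{E89,BEM}. The second is due to Eliashberg and
Murphy \cite[Theorem 1.1]{EM}. Let $W$ be a connected, almost symplectic
cobordism of dimension at least $4$ between non empty contact manifolds
$\partial_-W$ and $\partial_+W$, each of which has an overtwisted
component. Then $W$ carries a Liouville cobordism structure which
induces the given contact structures.

\begin{theorem}\label{tight} Let $S$ be a leaf with semisimple isotropy,
of dimension at least $4$, of a closed Poisson manifold. Then no closed
hypersurface of contact type of $S$ is overtwisted.\end{theorem}
\begin{proof} We use only that $S$ is connected and has a slow
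exhaustion $H$. Suppose that $Y$ is a connected, overtwisted
hypersurface of contact type. We may assume that $H$ vanishes near a
closed collar of $Y$.

We first reduce to the case where $Y$ separates $S$. If it does not, let
$\vartheta:S\to\mathbb{R}/\mathbb{Z}$ be zero outside a smaller collar,
and let it be a function of $s$ which goes once around the circle on the
collar. On the corresponding infinite cyclic covering, $\vartheta$ lifts
to a real function $\tilde\vartheta$, and
$H+(1+\tilde\vartheta^2)^{1/2}$ is an exhaustion. Its Hamiltonian vector
field is the lift of $X_H$ outside the collars. On the collars it is the
product of $R_\alpha$ with functions of $s$ which are uniformly bounded.
So this exhaustion is slow, and a lift of $Y$ separates the covering.

Let $S_-$ be the closure of the side of $Y$ on which $s<1$. Let $W$ be
the complement of an open ball in the interior of $Y\times[0,1]$, with
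$$\partial_-W=Y\times\{0\},\qquad
\partial_+W=S^{2n-1}\sqcup(Y\times\{1\}).$$
Near $\partial_-W$ take the symplectization of $\alpha$. Near $S^{2n-1}$
take the symplectic structure of an inner collar of the unit sphere of
$\mathbb{R}^{2n}$, with the matching orientation. Since $W$ retracts by
deformation onto the union of these two boundary components and an arc,
the two structures extend to an almost symplectic structure of $W$. On
$Y\times\{1\}$ choose an overtwisted contact structure in the induced
homotopy class. The theorem of Eliashberg and Murphy now makes $W$ a
Liouville cobordism.

After rescaling and inserting pieces of symplectizations, we can glue
$W$ to $S_-$. We then glue the complement of a ball of $\mathbb{C}P^n$
to $S^{2n-1}$, and the positive half of a symplectization to
$Y\times\{1\}$. The resulting symplectic manifold is connected and non
compact, and it contains a hyperplane. Extend $H|_{S_-}$ by zero over
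the compact pieces, and over the new end by a function of $s$ which
equals $s$ near infinity. Since $X_s$ is the Reeb vector field of a
closed manifold, this is a slow exhaustion. This contradicts Proposition
\ref{hyperplane}.\end{proof}

\begin{defin} {\rm A {\it Poisson filling} of a closed contact manifold
$Y$ is a compact, connected Poisson manifold with boundary $Y$ which, on
a collar $(1-\eta,1]\times Y$, is symplectic with the form $d(s\alpha)$,
where $\alpha$ is a contact form of $Y$.}\end{defin}

For symplectic fillings, the first assertion below is due to Gromov
\cite{Gr} and Eliashberg \cite{E90} in dimension $3$; for higher
dimensions see \cite{Ni,BEM,SSZ}.

\begin{corol}\label{fillings} An overtwisted contact manifold has no
Poisson filling. Every Poisson filling of the standard sphere
$S^{2n-1}$, $n\geq2$, is symplectic.\end{corol}
\begin{proof} Attach the positive half of the symplectization to a
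filling, and add a boundary at $r=0$ by means of (\ref{flat}). Then
extend the Poisson structure by zero to the double. We obtain a closed
Poisson manifold in which each component of $Y$ is a hypersurface of
contact type of an open leaf, and Theorem \ref{tight} applies. For the
standard sphere, attach instead a piece of the symplectization and the
complement of a ball of $\mathbb{C}P^n$, and use Theorem
\ref{compactleaf}.\end{proof}

Finally, we determine when singular points can be created near a closed,
orientable Lagrangian surface. By the Lagrangian neighborhood theorem,
this is a question about cotangent bundles.

\begin{theorem}\label{lagrangian} Let $\Sigma$ be a closed, connected,
orientable surface. There exists a non symplectic Poisson structure on
$T^*\Sigma$ which is the canonical one outside a compact set iff the
genus of $\Sigma$ is at least $2$.\end{theorem}
\begin{proof} Any disc bundle of $T^*T^2$ embeds symplectically in
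$\mathbb{R}^4$, near a large Lagrangian torus. Any disc bundle of
$T^*S^2$ embeds in $S^2\times S^2$, with factors of equal large area,
near the antidiagonal and away from the diagonal. The diagonal is a
symplectic sphere of self-intersection $2$. We can transfer a compactly
supported modification by these embeddings. Theorems \ref{hartogs} and
\ref{ruled} then show that it is symplectic.

For genus at least $2$ we use McDuff's manifold with disconnected
contact boundary \cite{M91}. Choose a hyperbolic metric on $\Sigma$. The
unit cotangent bundle $Y$ has a coframe $(\alpha,\beta,\theta)$, where
$\alpha$ is the canonical form and $\theta$ is the connection form, with
$$d\alpha=\theta\wedge\beta,\qquad d\theta=\alpha\wedge\beta.$$
The complement of the zero section is $(0,\infty)\times Y$, with the
canonical form $d(r\alpha)$. For $\lambda=a(r)\alpha+b(r)\theta$ we get
$$(d\lambda)^2=2(aa'-bb')\,dr\wedge\alpha\wedge\theta\wedge\beta.$$
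Take $a=0$ for $r\leq1/4$, $a'>0$ for $r>1/4$, and $a=r$ for $r\geq1$.
Take $b=e^{1/r}$ near $0$, $b'<0$ for $r<3/4$, and $b=0$ for
$r\geq3/4$. Then $d\lambda$ is symplectic, and it is canonical for
$r\geq1$. Near $r=0$ its Poisson tensor is (\ref{flat}) for the contact
form $\theta$. Hence it extends smoothly by zero over the zero section.
\end{proof}

\end{document}
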